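\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{microtype,parskip,enumitem}
\usepackage[colorlinks]{hyperref}

\setlist[enumerate]{leftmargin=2.4em,itemsep=3pt,topsep=5pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal T_M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
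\newcommand{\bP}{\mathbf P}

\begin{document}
\raggedbottom
\title[Bounded cohomology of volume-preserving groups]
{Bounded cohomology of volume-preserving diffeomorphism groups:
a converse to the transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact connected oriented manifold of dimension $n\ge3$
with a volume form $\mu$, and let $G$ be its fundamental group modulo
the center. We prove that the bounded cohomology algebra of the discrete
group $\Diff_0(M,\mu)$, together with its seminorm, depends only on $n$
and $G$. We then determine the $C^1$-continuous classes in every degree
$d\ge2$. Modulo classes that vanish on $\ell^1$-homology, they are
identified by a transfer map with the symmetric continuous bounded
classes of
$$\bigl(G\times\SL_n(\R)\bigr)^{\lfloor d/2\rfloor}.$$
No hypothesis on the fundamental group is needed, and dimensions three
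and four are included.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Few groups have nontrivial bounded cohomology, in the sense of Gromov
\cite{Gromov}, that can be described in every degree. The first examples,
due to Monod--Nariman \cite{MN}, were transformation groups of the circle
and of the disc. Their method, developed further in \cite{FMN}, relies on
compressing open sets. An invariant finite measure rules this out.

For measure-preserving groups, the known results are mostly lower bounds
obtained by \emph{transfer}, that is, by integrating a bounded cocycle of
a smaller group over the manifold. This idea goes back to Gambaudo--Ghys
\cite{GG} and Polterovich \cite{Polterovich} in degree two.
Brandenbursky--Marcinkowski \cite{BM} transferred classes of arbitrary
degree from the fundamental group, and Kimura \cite{Kimura} and Nitsche
\cite{Nitsche} integrated over several points. Earlier, Reznikov
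\cite{Reznikov} had used the derivative to transfer continuous classes
from $\SL_n(\R)$. Brandenbursky \cite{B} proved
infinite-dimensionality in all degrees $d\ge2$ for surfaces, and in higher
dimensions under hypotheses on the fundamental group. Since then,
Monod--Zhou \cite{MZ} have shown that nonabelian free groups have
infinite-dimensional bounded cohomology in all these degrees.

These results leave open how much of the bounded cohomology is reached by
transfer, and which features of the manifold it reflects. Even for the
ball of dimension at least three, the introduction of \cite{CFLM} reports
that nothing was known. In this paper we answer the second question for
volume-preserving diffeomorphisms in all dimensions $n\ge3$. We answer
the first one for $C^1$-continuous classes.

Throughout, $M$ is a compact connected oriented smooth manifold of
dimension $n\ge3$, possibly with boundary, and $\mu$ is a volume form of
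total volume one. We write $\cG=\Diff_0(M,\mu)$ for the group of time-one
maps of smooth volume-preserving isotopies with compact support in
$\Int M$. Put
$$
 \pi=\pi_1(M),\qquad G=\pi/Z(\pi),\qquad L=G\times\SL_n(\R),\qquad
 X=(0,1)^n.
$$
Coefficients are real. The symbols $H_b^*$ and $H_*^{\ell^1}$ always refer
to the underlying discrete group.

Consider pairs $(f,\gamma)$, where $f$ is a diffeomorphism with Jacobian
one between open subsets of $X$ of full measure, and $\gamma$ is a locally
constant $G$-valued function on the domain of $f$. Identify pairs that
agree on an open set of full measure. With the product
$(f,\gamma)(f',\gamma')=(ff',(\gamma\circ f')\gamma')$ they form a group
$\cF=\cF_n(G)$. It carries the cocycle
$$
 \beta\bigl((f,\gamma),x\bigr)=\bigl(\gamma(x),D_xf\bigr)\in L,\qquad
 \beta(ab,x)=\beta(a,bx)\,\beta(b,x).
$$

Triangulate $M$ so that each simplex lies in a volume-preserving chart.
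Cutting the images into cubes and translating these identifies open
subsets of full measure in $M$ and in $X$. Lift the simplices to the
covering of $M$ with deck group $G$. Every $f\in\cG$ has a canonical lift
to this covering, obtained by lifting an isotopy. In this way $\cG$
becomes a subgroup of $\cF$, and $\gamma$ becomes the cocycle of
\cite{BM}.

\begin{theorem}[All bounded classes]\label{thm:main}
Restriction is an isometric isomorphism of algebras
$$
 H_b^*\bigl(\cF_n(G)\bigr)\xrightarrow{\ \cong\ }
 H_b^*\bigl(\Diff_0(M,\mu)\bigr).
$$
In particular, the bounded cohomology and the reduced bounded cohomology
of $\Diff_0(M,\mu)$ depend only on $n$ and $G$.
\end{theorem}

\begin{corollary}\label{cor:functor}
Let $(M',\mu')$ be another such manifold of dimension $n$, with group
$G'$. An epimorphism $G\to G'$ induces an isometric embedding of algebras
$H_b^*(\mathcal T_{M'})\to H_b^*(\cG)$. It is an isomorphism if the kernel
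is amenable. In particular, all $n$-manifolds with amenable fundamental
group give the same algebra as the ball.
\end{corollary}

The second theorem concerns continuous classes. Give $\cG$ the
$C^1$-topology. For $f\in\cG$ the function $\beta(f,\cdot)$ has relatively
compact range, and it depends continuously on $f$ for convergence in
measure. For $\mathbf x\in X^k$ put
$\beta^k(f,\mathbf x)=(\beta(f,x_1),\ldots,\beta(f,x_k))$. If $c$ is a
continuous bounded homogeneous cocycle on $L^k$, then
\begin{equation}\label{eq:transfer}
 (\Gamma_kc)(f_0,\ldots,f_d)=\int_{X^k}
 c\bigl(\beta^k(f_0,\mathbf x),\ldots,\beta^k(f_d,\mathbf x)\bigr)
 \,d\mathbf x
\end{equation}
is a continuous bounded cocycle on $\cG$. A class on $L^k$ is
\emph{symmetric} if it is fixed by the permutation group $S_k$.

Call a bounded class \emph{null} if it vanishes on all $\ell^1$-cycles of
the underlying discrete group. For a topological group $K$, let
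$\cH^d(K)$ be the continuous bounded cohomology $H_{cb}^d(K)$ modulo null
classes.

\begin{theorem}[Continuous classes]\label{thm:cont}
Let $d\ge2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textbf{Injectivity.} For every $k\ge1$, the map
$\Gamma_k:H^d_{cb}(L^k)^{S_k}\to H_b^d(\cG)$ is injective.
\item \textbf{Approximation.} Every class in $H_b^d(\cG)$ with a
$C^1$-continuous representative is represented by the pointwise limit of a
uniformly bounded net of transfers \eqref{eq:transfer}, with varying $k$.
\item \textbf{Computation.} For every $k\ge\lfloor d/2\rfloor$, the
transfer is an isomorphism
$$
 \Gamma_k:\cH^d\bigl((G\times\SL_n(\R))^k\bigr)^{S_k}
 \xrightarrow{\ \cong\ }\cH^d\bigl(\Diff_0(M,\mu)\bigr).
$$
\end{enumerate}
\end{theorem}

Null classes vanish in ordinary cohomology. Thus every characteristic
class of flat $\cG$-bundles given by a bounded $C^1$-continuous cocycle is
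a transfer. Moreover, $H^q_{cb}(\SL_n(\R))=0$ for $q=1,2,3$ and $n\ge3$
\cite{BurgerMonod,Monod04}. Hence $H_{cb}^q(L)=H_b^q(G)$ in these degrees
\cite[Section~12]{Monod}, and we obtain the following.

\begin{corollary}
For $d=2,3$, the transfer of \cite{BM} is an isomorphism
$\cH^d(G)\cong\cH^d(\cG)$. In particular,
$\cH^2(\cG)=\cH^3(\cG)=0$ if $\pi$ is amenable.
\end{corollary}

\begin{proof}[Sketch of the proofs]
Measure the distance between two elements of $\cF$ by the volume of the
set where their germs differ.
\begin{itemize}[leftmargin=1.5em,itemsep=5pt]
\item The subgroup $\cG$ is dense in $\cF$. Hence $\cF$ is a quotient of a
group of convergent sequences in $\cG$, and a bounded cocycle on $\cG$
extends to sequences by an ultralimit. Theorem~\ref{thm:main} follows
once the sequences converging to the identity form a boundedly acyclic
group.
\item Such sequences have small support, so volume no longer obstructs
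displacement, but topology does. We remove the handles of the support one
index at a time. By \cite{MZ} we may work with isotopies instead of their
endpoints. The isotopy extension theorem then gives transitivity on
disjoint families of moving co-cores, with no knotting or linking to
consider.
\item On piecewise affine elements, every bounded class has a
representative that depends only on the distribution of $\beta$. The
reason is that piecewise translations almost commute with suitable
conjugates.
\item A continuous class is determined by piecewise affine approximations.
Sampling the distribution at $k$ points expresses it as a limit of
transfers from the discrete groups $L^k$. A second use of continuity
replaces $L$ by a cocompact lattice, and this makes the transferred
cocycles continuous.\qedhere
\end{itemize}
\end{proof}

The use of germs and of generic semi-simplicial sets follows
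\cite{MN,FMN}. General position of handles was applied to diffeomorphism
groups by Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi \cite{Tsuboi}.

\section{Vanishing theorems and dense subgroups}\label{sec:2}

As in \cite{BM,B}, cochains are homogeneous and invariant under right
multiplication. A group is \emph{boundedly acyclic} if its bounded
cohomology vanishes in positive degrees. We say that a group has
\emph{displacement} if for every finitely generated subgroup $H$ it
contains an element $\tau$ satisfying one of the two conditions
$$
 \tau^2=1\ \text{ and }\ [H,\tau H\tau^{-1}]=1,\qquad\text{or}\qquad
 [H,\tau^pH\tau^{-p}]=1\ \text{ for all }p\ge1.
$$
We use the following known results.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item An epimorphism induces an isometric embedding in bounded cohomology
\cite[Theorems~D and~D$'$]{MZ}.
\item A group with displacement is boundedly acyclic
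\cite[Theorem~1.3]{CFLM}.
\item An epimorphism with boundedly acyclic kernel induces an isomorphism
in bounded cohomology \cite[Proposition~2.4]{MN}.
\item Let $K$ act on a connected boundedly acyclic semi-simplicial set
$Y_\bullet$. If all stabilizers are retracts of one boundedly acyclic
group, then $H_b^*(K)\cong H_b^*(Y_\bullet/K)$ \cite[Theorem~3.3]{MN}.
(The retractions supply the uniform bound on vanishing moduli required
there.) If $Y_p=Y^{p+1}$ for a $K$-set $Y$, the isomorphism is induced by
an orbit map \cite[Corollary~5.15]{LLM}.
\item A homomorphism induces isomorphisms in all degrees of bounded
cohomology if and only if it does so in $\ell^1$-homology \cite{MM,Loh}.
\end{enumerate}
An $\ell^1$-cycle has countable support. Hence, by (E), a group is
boundedly acyclic if each of its countable subgroups lies in a boundedly
acyclic subgroup.

Fix a nonprincipal ultrafilter $\omega$ on $\N$. Let $K^\omega$ be the
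group of sequences in $K$ modulo equality for $\omega$-almost all indices.
Taking ultralimits of bounded cochains gives a map
$H_b^*(K)\to H_b^*(K^\omega)$, $u\mapsto u^\omega$, of norm at most one.
The restriction of $u^\omega$ to constant sequences is $u$. If $K$ has a
bi-invariant metric, let $N(K)\lhd K^\omega$ consist of the sequences that
tend to the identity along $\omega$.

\begin{lemma}\label{lem:dense}
Let $K'$ be a dense subgroup of a group $K$ with a bi-invariant metric.
If $N(K)$ and $N(K')$ are boundedly acyclic, then restriction
$H_b^*(K)\to H_b^*(K')$ is an isometric isomorphism.
\end{lemma}

\begin{proof}
Let $E\le K^\omega$ consist of the sequences with an $\omega$-limit in
$K$, and put $E'=E\cap(K')^\omega$. The limit maps $q:E\to K$ and
$q':E'\to K$ are epimorphisms with kernels $N(K)$ and $N(K')$. By (A) and
(C), they induce isometric isomorphisms.

For $u\in H_b^*(K)$, write $u^\omega|_E=q^*w$. Restriction to constant
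sequences gives $w=u$. Therefore
$(q')^*u=(u|_{K'})^\omega|_{E'}$. This shows that restriction is injective
and that $\|u\|\le\|u|_{K'}\|$. For $v\in H_b^*(K')$, write
$v^\omega|_{E'}=(q')^*u$. Restriction to constant sequences gives
$u|_{K'}=v$.
\end{proof}

For $a,b\in\cF$, let $\dist(a,b)$ be the measure of the set where their
germs differ. This is a bi-invariant metric. Let $\cA\le\cF$ consist of
the elements for which $\beta$ takes finitely many values. These elements
are locally affine. Let $\cI\le\cA$ be defined by $\beta=1$. A
\emph{coloring} is a finite family of disjoint open subsets of $X$ of
total measure one.

\begin{lemma}\label{lem:cubes}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $U,V\subset\R^n$ be open sets of equal finite volume and let
$\ell\in L$. There is a pair $(f,\gamma)$ with $\beta=\ell$, where $f$ is
a diffeomorphism between open subsets of full measure in $U$ and $V$.
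\item Let $a_1,\ldots,a_r\in\cF$ and $\sum_i\dist(a_i,1)<\eps<1/2$. There
is $\tau\in\cI$ with $\tau^2=1$, $\dist(\tau,1)<2\eps$ and
$[a_i,\tau a_l\tau]=1$ for all $i,l$.
\item Fix a coloring. Suppose that outside a set of measure less than
$\eps$ the elements $a_1,\ldots,a_r\in\cA$ preserve colors and have
$\beta=1$. There is a color-preserving $\tau\in\cI$ with $\tau^2=1$ and
$\dist([a_i,\tau a_l\tau],1)<4\eps$ for all $i,l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After a linear map we may assume $\ell=1$. Choose in $U$ and in $V$
equally many dyadic cubes of one size, filling at least half of the
volume. Match them by translations, remove their closures, and repeat.

(ii) Choose a finite union $V$ of open cubes, of measure greater than
$1-\eps$, on which all $a_i$ are trivial. By (i), some $\tau$ exchanges
$X\setminus\overline V$ with an open subset of $V$ and fixes the rest.

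(iii) Near a compact set of measure greater than $1-\eps$, the $a_i$ are
color-preserving local translations by finitely many vectors. These
generate a free abelian group, which acts freely on the torus
$\R^n/R\Z^n\supset X$ for a suitable $R>1$. Apply the Rokhlin lemma
\cite{KW} to this action. Replace the base of the tower first by a compact
subset, and then by the cubes of a fine grid that meet this subset. We
obtain finitely many disjoint congruent cubes, as small as we wish, which
cover the torus up to arbitrarily small measure. Each of our vectors
carries all but an arbitrarily small proportion of them to cubes of the
family.

Keep the cubes contained in a single color. Then $\dist(a_i,a_i')<\eps$
for some $a_i'\in\cI$ that permutes the cubes of each color by
translations and fixes the remaining points. If a color has $m$ cubes,
cut each into $m$ equal parallel slabs. Let $\tau$ translate slab $p$ of
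cube $q$ to slab $q$ of cube $p$. The $a_i'$ act on the cube index and the
$\tau a_l'\tau$ act on the slab index, so they commute. The estimate
follows from bi-invariance.
\end{proof}

\begin{lemma}\label{lem:I}
If $\cI\le K\le\cF$, then $N(K)$ is boundedly acyclic. The group $\cI$ is
boundedly acyclic.
\end{lemma}

\begin{proof}
By parts (ii) and (iii) of Lemma~\ref{lem:cubes}, the groups $N(K)$ and
$\cI^\omega/N(\cI)$ have displacement. By (B) and (C), $N(K)$ and
$\cI^\omega$ are boundedly acyclic. Every class $u$ on $\cI$ is the
restriction of $u^\omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:3}

We use Moser's argument \cite{Moser} in the following standard forms. Let
$U$ be a connected manifold without boundary, with a volume form, and let
$C\subset U$ be closed with connected complement. All isotopies have
compact support. An isotopy that preserves volume near $C$ agrees near $C$
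with a volume-preserving isotopy. Suppose that only its time-one map $g$
preserves volume near $C$. Then there is a volume-preserving isotopy whose
time-one map agrees with $g$ near $C$, and which moves the points of $C$
along homotopic paths. If $g$ preserves volume everywhere, this isotopy
can be chosen to end at $g$.

\begin{lemma}\label{lem:balls}
Let $a\in\cF$. Given finitely many disjoint closed balls in its domain,
some $f\in\cG$ agrees with $a$ near them. In particular, $\cG$ is dense in
$\cF$.
\end{lemma}

\begin{proof}
By the disc theorem, there is a smooth isotopy of $M$ that ends at the
given embeddings of the balls and moves their centers along paths in the
classes prescribed by $\gamma$. The complement of the balls is connected,
so Moser's argument applies. Density follows from the Vitali covering
theorem.
\end{proof}

Our aim is now to prove that $N(\cG)$ is boundedly acyclic.

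\subsection{Moving co-cores}

Let $U$ be an $n$-manifold without boundary and let $1\le m\le n/2$. Let
$D_z$ be a smooth family of pairwise disjoint $m$-dimensional
submanifolds, closed in $U$, indexed by an open ball $Z$. A \emph{motion}
is an isotopy of embeddings of some $D_z$ into $U$, for $0\le t\le1$,
which equals the inclusion for small $t$ and outside a compact set. Two
motions are \emph{disjoint} if their images are disjoint at every time.

\begin{lemma}\label{lem:motions}
Let $Q_1^0,\ldots,Q_r^0$ be motions. There are motions $Q_a^1,Q_a^2$, for
$1\le a\le r$, and a motion $Q_*$ with the following properties for
$i=1,2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q_a^i$ is disjoint from $Q_a^{i-1}$.
\item If $Q_a^0$ and $Q_b^0$ are disjoint, then $Q_a^i$ is disjoint from
$Q_b^{i-1}$ and from $Q_b^i$.
\item $Q_*$ is disjoint from every $Q_a^2$.
\end{enumerate}
\end{lemma}

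\begin{proof}
Extend $Q_a^0$ to an ambient isotopy, and apply it to two nearby members
of the family $D_z$. Choose all these new parameters distinct. This gives
$Q_a^1,Q_a^2$ satisfying (i) and (ii). Both conditions are open, so we may
put the $2r$ new motions in general position. We call their images
\emph{sheets}.

There are no triple points, since $3m+1<2n$. Outside a finite set
$E\subset(0,1)\times U$, the sheets are pairwise transverse at each time.
Near a point of $E$ at time $t_0$, the two sheets involved have the usual
normal form
$$
 \{y=0,\ v=0\},\qquad\{y=\varphi_t,\ u=0\}
$$
in time-dependent coordinates. If $n=2m+1$, the coordinates are
$(y,u,v)\in\R\times\R^m\times\R^m$, and $\varphi_t=t-t_0$. If $n=2m$, they
are $(x,y,u,v)\in\R^2\times\R^{m-1}\times\R^{m-1}$, and
$\varphi_t=x^2\pm(t-t_0)$. The plus sign describes the \emph{death} of two
intersection points, and the minus sign their \emph{birth}. If $n>2m+1$,
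then $E$ is empty.

\emph{A flow preserving the sheets.}
Choose a vector field on $([0,1]\times U)\setminus E$ with $t$-component
one, tangent to the trace of every sheet, and equal to $\partial_t$ for
small $t$ and outside a compact set. We require it to preserve $u$ and $v$
near $E$. Near a birth we also require it to preserve $x$ for $t\le t_0$.
Such fields exist locally, the last condition being possible because the
sheets are disjoint before a birth. A partition of unity gives a global
one.

A forward trajectory either reaches time one or tends to a point of $E$.
Let $B_t\subset U$ be the set of points at time $t$ with the second
behavior. Their trajectories eventually lie in $\{u=v=0\}$, and in
$\{x=u=v=0\}$ in the case of a birth. Pull these sets back from rational
times by the flow. It follows that $B_t$ lies in a countable union of
submanifolds of dimension at most two, and of dimension at most one if
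there are no deaths. The intersection of $B_t$ with a sheet lies in a
countable union of curves.

Suppose that $m+2<n$ or that there are no deaths. Note that $m+1<n$ in all
cases. Take an unused $D_z$. During a short initial interval $[0,t]$,
perturb it with compact support so that it misses $B_t$. Then let it
follow the flow. This is the required $Q_*$.

\emph{Dimension four.}
The only remaining case is $n=4$, $m=2$. We modify the $Q_a^2$ so that no
deaths occur among them. The preceding argument, applied to the sheets
$Q_a^2$ alone, then gives $Q_*$.

Keep the flow chosen above for all $2r$ sheets, and treat the deaths
between pairs $Q_a^2,Q_b^2$ in order of time. At a time $t$ just after
such a death, the two sheets are joined by the short arc
$\{x=u=v=0,\ 0\le y\le t-t_0\}$. A finger move along this arc restores
the two intersection points. Perturb the arc, with its ends sliding on the
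sheets, so that it misses $B_t$. This is possible by the dimension bounds
above. A small compact neighborhood $V$ of the arc is then carried by the
flow up to time one. Its trace avoids $E$, all other sheets, and the
traces of the neighborhoods chosen earlier.

Near the point of death, hold back one of the two sheets so that the two
intersection points survive. Narrow the resulting bump to a finger along
the arc, contained in $V$, and let the finger follow the flow from time
$t$ on. The two intersection points stay transverse up to time one. New
intersections occur only between $Q_a^2$ and $Q_b^2$, which already met.
Hence (i) and (ii) are preserved, and one death has been removed.
\end{proof}

Let $P(U)$ be the group, under pointwise composition, of compactly
supported volume-preserving isotopies of $U$ that equal the identity for
small $t$.

Every motion is induced by an element of $P(U)$. Indeed, let $\xi$ be its
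velocity, and let $y_1=\cdots=y_{n-m}=0$ define the sheet locally. Since
$m<n-1$, we can write
$$
 \iota_\xi\mu=\sum_idy_i\wedge\eta_i=d\Bigl(\sum_iy_i\eta_i\Bigr)
 \qquad\text{along the sheet}.
$$
These local primitives vanish on the sheet, so they can be patched by a
partition of unity, smoothly in $t$. This extends $\xi$ to a compactly
supported divergence-free field.

\subsection{Removing handles}

Let $h\le n-1$. A \emph{filtered handlebody of index $h$ and depth $r$}
consists of the following data:
\begin{itemize}[leftmargin=1.5em]
\item the interior $W$ of a compact connected $n$-manifold built from
handles of index at most $h$, with a volume form $\mu$ of finite volume;
\item open sets $U^0\subset\cdots\subset U^r\subset W$ with
$\mu(U^{i+1})>r\mu(U^i)$, each obtained by deleting finitely many disjoint
closed half-balls based on the boundary.
\end{itemize}
Each $U^i$ is diffeomorphic to $W$. The half-balls serve as a reserve of
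volume.

Consider a family $(W_j)_{j\in J}$ of filtered handlebodies of index $h$,
with unbounded depths $r_j$. In this subsection \emph{almost all} $j$
means all $j$ with $r_j$ sufficiently large. The \emph{group of the
family} is the group $\bP$ of all $(f_j)$ with $f_j\in P(U_j^i)$ for
almost all $j$ and some $i$ independent of $j$. Two elements are
identified if they agree for almost all $j$.

\begin{proposition}\label{prop:handles}
The group $\bP$ is boundedly acyclic.
\end{proposition}

\begin{proof}
We use induction on $h$.

\emph{The case $2h<n$.}
We show that $\bP$ has displacement. Take finitely many elements, all at
level $i$. Fix $j$ with $r_j>i$ and omit it from the notation. The
supports lie in the interior of a compact core $C\subset U^i$, which is a
regular neighborhood of a spine of dimension at most $h$. Let $C'$ be a
larger core. Compress $C'$ towards the spine, move it off the spine by
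general position, and push it out of $C$ along the collar. This gives the
time-one map $g$ of an isotopy of $U^i$ with
$g(C')\subset C'\setminus C$. Thus the sets $g^p(C)$ are pairwise
disjoint.

Since $r\mu(C)<\mu(U^{i+1})$, there is a volume form $\nu$ on $U^{i+1}$
that equals $(g^p)_*\mu$ near $g^p(C)$ for $0\le p<r$, equals $\mu$
outside a compact set, and has the same total volume. Moser's theorem
gives a diffeomorphism $\psi$, compactly supported in
$U^{i+1}\setminus C$, with $\psi_*\nu=\mu$. Then $\psi g\psi^{-1}$
preserves $\mu$ near the sets $\psi g^p(C)$, $0\le p<r-1$. Their union has
connected complement, since the spine has codimension at least two. Hence
some element of $P(U^{i+1})$ ends at a map $\tau$ with
$\tau^p(C)=\psi g^p(C)$ for $0\le p<r$. Reparametrize this isotopy so that
it reaches $\tau$ before the given isotopies begin to move. For each
$p\ge1$ we have $p<r_j$ for almost all $j$. So $\bP$ has displacement, and
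(B) applies.

\emph{The case $2h\ge n$.}
Put $m=n-h$. We may assume that each $W_j$ has an $h$-handle and that
these handles are attached last. For $z$ in a small open ball
$Z\subset D^h$, let $D_{j,z}$ be the union of the co-cores
$\{z\}\times\Int D^m$ of all $h$-handles of $W_j$. After an isotopy of the
handle decomposition, these co-cores lie in $U_j^0$.

For $\mathbf z=(z_j)$, taken modulo equality for almost all $j$, let
$\bP_{\mathbf z}\le\bP$ consist of the families with $f_j$ supported away
from $D_{j,z_j}$. A \emph{vertex} is a pair
$(\mathbf z,f\bP_{\mathbf z})$ with $f\in\bP$. It determines a motion of
$D_{j,z_j}$ for almost all $j$. Let $Y_p$ be the set of $(p+1)$-tuples of
vertices whose motions are pairwise disjoint for almost all $j$. The group
$\bP$ acts on $Y_\bullet$. We check the hypotheses of (D).

Given a finite set of vertices, apply Lemma~\ref{lem:motions} in each
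$U_j^i$, with a common level $i$. Conditions (i) and (ii) give two
successive prism homotopies of the subcomplex spanned by these vertices,
and (iii) gives a cone. Thus the inclusion of this subcomplex is
null-homotopic on augmented chains, by a homotopy of norm at most $2p+3$
in degree $p$. An ultralimit over the finite sets of vertices gives a
bounded contracting homotopy on cochains. Hence $Y_\bullet$ is connected
and boundedly acyclic.

Let $(\mathbf z_a,f^a\bP_{\mathbf z_a})$, $0\le a\le p$, be a simplex. The
complement of the co-cores is connected, since $h\ge2$. By isotopy
extension and Moser's argument, a single $f\in\bP$ agrees with each $f^a$
near the corresponding co-cores. Hence $Y_p/\bP$ is the set of tuples
$(\mathbf z_0,\ldots,\mathbf z_p)$ whose entries are distinct for almost
all $j$. Every finite set of its vertices has a cone point, so
$Y_\bullet/\bP$ is boundedly acyclic by the same ultralimit argument.

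Finally, the stabilizer of this simplex is conjugate to
$\bigcap_a\bP_{\mathbf z_a}$. This is the group of the family obtained by
deleting the co-cores. Deleting $p+1$ parallel co-cores replaces an
$h$-handle by $p$ handles of index $h-1$, and changes neither the
half-balls nor the volumes. So the new family has index $h-1$. All
stabilizers are retracts of the group of the disjoint union of these new
families, which is boundedly acyclic by induction. Now (D) completes the
proof.
\end{proof}

\subsection{Diffeomorphisms with small support}

\begin{proposition}\label{prop:thin}
The group $N(\cG)$ is boundedly acyclic.
\end{proposition}

\begin{proof}
We place a given countable subgroup inside a boundedly acyclic one. All
limits are taken along $\omega$. A diagonal argument gives open sets
$O_j\subset\Int M$ with $\mu(O_j)\to1$ such that, for each element $(f_j)$
of the subgroup, the canonical lift of $f_j$ is the identity over $O_j$
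for $\omega$-almost all $j$.

Fill $O_j$, up to measure tending to zero, by finitely many disjoint
closed round balls in volume-preserving charts. In the lower half of each
ball choose a smooth closed ball that fills almost all of that half, and
whose boundary contains a concentric disc filling almost all of the
equatorial disc. Let $W_j$ be $\Int M$ with these smooth balls deleted.
It is the interior of a compact connected manifold with nonempty boundary,
so it has index at most $n-1$. Let $U_j^0$ be obtained from $W_j$ by
deleting slightly smaller upper half-balls. Then $\mu(U_j^0)\to0$ and
$\mu(W_j)\to1/2$. By shrinking the half-balls we make $W_j$ a filtered
handlebody of depth $r_j\to\infty$ with $\mu(U_j^{r_j})\to0$.

Let $N_1\le N(\cG)$ consist of the $(f_j)$ such that, for some $i$ and
$\omega$-almost all $j$, the canonical lift of $f_j$ is the identity over
a neighborhood of $M\setminus U_j^i$. It contains the given subgroup.
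Taking time-one maps gives a homomorphism $\bP\to N_1$ with normal image
$N_0$. By Proposition~\ref{prop:handles} and (A), $N_0$ is boundedly
acyclic. By (C), it remains to show that $N_1/N_0$ is amenable. We show
that it is nilpotent.

Fix $i$ and $j$. The components of $\Int M\setminus U_j^i$ have
neighborhood bases of smooth balls. Choose a frame at one point of each.
An isotopy of $M$ ending at $f_j$ moves these frames along loops. By the
condition on the lift, their classes lie in the preimage of $Z(\pi)$ in
the fundamental group of the oriented frame bundle. This preimage is a
central extension of an abelian group. For a commutator $[[f,f'],f'']$,
with the corresponding commutator of isotopies, all these loops are
therefore null-homotopic. Since $n\ge3$, so is the associated loop of
embeddings of disjoint balls around the components. By isotopy extension,
the commutator is isotopic to the identity with compact support in
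$U_j^i$. By Moser's argument, it lies in $N_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:dense} to $\cG\le\cF$. Its hypotheses hold by
Lemmas~\ref{lem:I} and~\ref{lem:balls} and
Proposition~\ref{prop:thin}. Restriction preserves cup products.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:functor}]
Let $\cF'(G)\le\cF_n(G)$ consist of the pairs in which $\gamma$ takes
finitely many values. It contains $\cI$ and $\cG$. By
Lemmas~\ref{lem:dense} and~\ref{lem:I}, it has the same bounded cohomology
as $\cF_n(G)$. The map $\cF'(G)\to\cF'(G')$ is onto, and its kernel is a
directed union of finite powers of $\ker(G\to G')$. Apply (A), (C) and
Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of Theorem~\ref{thm:cont}}\label{sec:4}

Cut $X$ into $k$ equal parallel slabs. Let $\cA_k\le\cA$ consist of the
elements that preserve each slab and have constant $\beta$ on it. These
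constants define a homomorphism
$$
 \lambda_k:\cA_k\longrightarrow L^k.
$$
It is onto by Lemma~\ref{lem:cubes}(i), and its kernel is isomorphic to
$\cI^k$. By Lemma~\ref{lem:I} and (C), it induces an isomorphism in
bounded cohomology.

\subsection{Dependence on the distribution}

For a tuple $\mathbf a=(a_0,\ldots,a_d)$ in $\cA$, let $\kappa(\mathbf a)$
be the image of Lebesgue measure under
$$
 X\longrightarrow L^{d+1}/L,\qquad
 x\longmapsto\bigl(\beta(a_0,x),\ldots,\beta(a_d,x)\bigr)L.
$$
This is a finitely supported probability measure.

Fix a bounded $d$-cocycle $\tilde c$ on $\cF$. Let $J$ be a set with an
ultrafilter and with positive numbers $\eps_j$ tending to zero along it.
Let a group $F$ act on probability spaces $Y_j$, preserving the measures.
A measurable cocycle $\sigma_j:F\times Y_j\to\cF$ is \emph{simple} if each
$\sigma_j(g,\cdot)$ takes finitely many values. For a family of simple
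cocycles, let $\langle\sigma_j\rangle\in H_b^d(F)$ be the class of
$$
 \mathbf g=(g_0,\ldots,g_d)\longmapsto
 \lim_j\int_{Y_j}\tilde c\bigl(\sigma_j(\mathbf g,y)\bigr)\,dy.
$$
Homomorphisms are regarded as cocycles independent of $y$.

\begin{lemma}\label{lem:law}
Let $\sigma_j,\sigma_j'$ be simple cocycles over $Y_j$. Then
$\langle\sigma_j\rangle=\langle\sigma'_j\rangle$ under either of the
following conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $g\in F$,
$\lim_j\int\dist(\sigma_j(g,y),\sigma'_j(g,y))\,dy=0$.
\item The cocycles take values in $\cA$, and for every
$\mathbf g\in F^{d+1}$,
$$
 \lim_j\int\bigl\|\kappa(\sigma_j(\mathbf g,y))
 -\kappa(\sigma'_j(\mathbf g,y))\bigr\|_1\,dy=0.
$$
\end{enumerate}
Moreover, there are a bounded cochain $b$ on $\cA$ and uniformly bounded
cocycles $c_k$ on the discrete groups $L^k$ such that
\begin{equation}\label{eq:ck}
 \tilde c=\lambda_k^*c_k+\delta b\quad\text{on }\cA_k\qquad(k\ge1).
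\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf F$ be the group of families of measurable maps
$a_j:Y_j\to\cF$ with finitely many values, modulo agreement on sets whose
measure tends to one. Form $\mathbf F\rtimes F$, with product
$(a,g)(a',g')=((a\circ g')a',gg')$. Integrating $\tilde c$ over $Y_j$ and
passing to the limit defines a bounded class $\mathbf u$ on this group.
The class $\langle\sigma_j\rangle$ is its pullback under the homomorphism
$g\mapsto((\sigma_j(g,\cdot))_j,g)$.

Let $\mathbf N\le\mathbf F$ be defined by
$\lim_j\int\dist(a_j(y),1)\,dy=0$. It is normal in $\mathbf F\rtimes F$.
Given finitely many of its elements, Lemma~\ref{lem:cubes}(ii) applies for
all $y$ outside sets whose measure tends to zero. Hence $\mathbf N$ has
displacement. By (B) and (C), $\mathbf u$ descends to
$(\mathbf F/\mathbf N)\rtimes F$. This proves the assertion under (i).

Let $\mathbf A\le\mathbf F/\mathbf N$ be the image of the $\cA$-valued
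families. Let $\mathbf I\le\mathbf A$ consist of those with
$\beta(a_j(y),x)=1$ outside subsets of $Y_j\times X$ whose measure tends
to zero. A coset $\mathbf I(a,g)$ in $\mathbf A\rtimes F$ is determined by
$g$ and by the functions $\beta(a_j(y),x)$, up to such subsets. Consider
the right action on finite tuples of cosets. After conjugation, the
stabilizer of a tuple consists of the elements of $\mathbf I$ that
preserve, outside such subsets, a coloring depending on $j$ and $y$. Apply
Lemma~\ref{lem:cubes}(iii) for each $j$ and $y$. It shows that each
stabilizer has displacement with $\tau^2=1$. The same is then true of the
direct sum of all stabilizers. By (B) and (D), the restriction of
$\mathbf u$ to $\mathbf A\rtimes F$ is represented by an invariant bounded
cocycle $\Psi$ on the set of cosets.

Assume (ii) and fix $\mathbf g$. By Lemma~\ref{lem:cubes}(i), we can
choose $a_j(y)\in\cA$ so that
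$$
 \beta\bigl(\sigma_j(g_i,y)a_j(y),x\bigr)
 =\beta\bigl(\sigma'_j(g_i,y),x\bigr)\qquad(0\le i\le d)
$$
outside a set of $x$ of measure at most the distance between the two
distributions. To do so, match open sets of equal measure on which the two
tuples are constant and have the same image in $L^{d+1}/L$, and let
$\beta(a_j(y),\cdot)$ be the required right factor. Thus the two tuples of
cosets lie in one orbit, and the two pullbacks of $\Psi$ coincide.

Finally, take $F$ trivial and each $Y_j$ a point, and restrict $\Psi$ to
constant families. We get $\tilde c=\Psi+\delta b$ on $\cA$, where
$\Psi(\mathbf a)$ depends only on the functions $\beta(a_i,\cdot)$. Its
restriction to $\cA_k$ factors through $\lambda_k$. This gives
\eqref{eq:ck}.
\end{proof}

\subsection{Approximation by transfers}

The next lemma is a version of the conservative pasting lemma; compare
\cite{AM}.

\begin{lemma}\label{lem:paste}
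Let $\eps>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $C^1$-neighborhood of $f\in\cG$ contains some $f'$ with
$\dist(f',a)<\eps$ for an element $a\in\cA$.
\item Let $\ell\in L^k$. For $\ell'$ near $\ell$ there are
$f_{\ell,\ell'}\in\cG$ and $a_{\ell,\ell'}\in\cA_k$ such that
$$
 \lambda_k(a_{\ell,\ell'})=\ell',\qquad
 \dist(f_{\ell,\ell'},a_{\ell,\ell'})<\eps,
$$
and $f_{\ell,\ell'}\to f_{\ell,\ell}$ in $C^1$ as $\ell'\to\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the closed unit ball, and fix a concentric smaller ball $B'$
that fills almost all of it. Consider a $C^\infty$-small isotopy of
volume-preserving embeddings $B\to\R^n$, starting at the inclusion. Its
velocity field $\xi$ satisfies $\iota_\xi\mu=d\eta$ with $\eta$ small.
Cutting off $\eta$ gives a $C^\infty$-small volume-preserving isotopy
supported in $\Int B$ that agrees with the given one on $B'$.

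(i) Cover most of a compact subset of the domain of $f$ in $X$, of measure
close to one, by disjoint balls of small radius. On each ball write
$f=A\circ g$, where $A$ is the affine approximation at the center. After
rescaling the ball to $B$, the map $g$ tends to the inclusion in
$C^\infty$ as the radius tends to zero, uniformly in the center. The
isotopy $v\mapsto g(tv)/t$ is then small and preserves volume. We obtain
$h$, supported in the balls, that equals $g$ on the smaller concentric
balls. Rescaling does not change first derivatives, so $h$ is
$C^1$-small. The map $f'=fh^{-1}$ is affine on the images under $h$ of the
smaller balls. Extend this restriction to $a\in\cA$ by
Lemma~\ref{lem:cubes}(i).

(ii) Lift $\ell$ to $\cA_k$. By Lemma~\ref{lem:balls}, some
$f_{\ell,\ell}\in\cG$ agrees with the lift on finitely many balls in the
slabs, of total measure close to one. On each ball, precompose with a
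small diffeomorphism as above that is linear about the center on the
smaller ball, and that changes $\beta$ there to the relevant coordinate of
$\ell'$. This gives $f_{\ell,\ell'}$. Lemma~\ref{lem:cubes}(i), applied in
each slab, gives $a_{\ell,\ell'}$.
\end{proof}

Let $\Lambda\le L$ be the product of $G$ with a cocompact lattice in
$\SL_n(\R)$ \cite{Borel}. Give $L/\Lambda$ its invariant probability
measure. Choose a bounded Borel section $s:L/\Lambda\to\SL_n(\R)\le L$,
and put
$$
 \alpha(\ell,z)=s(\ell z)^{-1}\ell\,s(z)\in\Lambda.
$$
This cocycle takes finitely many values when $\ell$ stays in a compact
set. The map $\ell\mapsto\alpha(\ell,\cdot)$ is continuous in measure.
Hence a bounded cocycle $c$ on $\Lambda^k$ gives a continuous bounded
cocycle
$$
 \bar c(\ell_0,\ldots,\ell_d)=\int_{(L/\Lambda)^k}
 c\bigl(\alpha(\ell_0,\mathbf z),\ldots,\alpha(\ell_d,\mathbf z)\bigr)
 \,d\mathbf z
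$$
on $L^k$, where $\alpha$ is applied in each coordinate.

\begin{proof}[Proof of Theorem~\ref{thm:cont}\textup{(b)}]
Let $u\in H_b^d(\cG)$ be represented by a $C^1$-continuous cocycle $c$.
By Theorem~\ref{thm:main}, there is a bounded cocycle $\tilde c$ on $\cF$
whose restriction represents $u$. For $\cG$-valued cocycles $\sigma_j$, we
may use $c$ in place of $\tilde c$ to compute $\langle\sigma_j\rangle$.
Let $c_k$ be as in \eqref{eq:ck}. We prove that
\begin{equation}\label{eq:limit}
 u=\bigl[\lim_j\Gamma_{k_j}\bar c_{k_j}\bigr]
\end{equation}
for suitable integers $k_j$.

Let $\rho:F\to\cG$ be an epimorphism from a free group. Let $J$ be the set
of nonempty finite subsets of $F$, with an ultrafilter containing all sets
$\{j:j\supset j_0\}$, and put $\eps_j=1/|j|$. By
Lemma~\ref{lem:paste}(i), there are homomorphisms $\rho_j:F\to\cG$ and
$\rho'_j:F\to\cA$ such that, for every $g\in F$,
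$$
 \rho_j(g)\to\rho(g)\ \text{ in }C^1,\qquad
 \dist\bigl(\rho_j(g),\rho'_j(g)\bigr)\to0.
$$
Put $\theta(g,x)=\beta(\rho(g),x)$ and
$\theta_j(g,x)=\beta(\rho_j'(g),x)$. These are cocycles over the actions
$\rho$ and $\rho'_j$ on $X$, and $\theta_j(g,\cdot)\to\theta(g,\cdot)$ in
measure.

A cocycle $\vartheta:F\times\Omega\to L$ defines a measure-preserving
action on $\Omega\times L/\Lambda$. For a Borel map $s':L/\Lambda\to L$,
define a cocycle over this action by
$$
 \vartheta^{s'}\bigl(g,(x,z)\bigr)
 =s'\bigl(\vartheta(g,x)z\bigr)^{-1}\vartheta(g,x)\,s'(z).
$$
The three cocycles $\theta_j$, $\theta_j^s$ and $\theta^s$ are simple. For
each of them, a tuple $\mathbf g\in j^{d+1}$ has a finitely supported
distribution on $L^{d+1}/L$. Choose $k_j$ so large that each of these
distributions is at mean $\ell^1$-distance less than $\eps_j$ from the
empirical distribution of $k_j$ independent samples.

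For simple cocycles $\vartheta_j:F\times\Omega_j\to L$, let
$[\vartheta_j]\in H_b^d(F)$ be the class of
$$
 \mathbf g\longmapsto\lim_j\int_{\Omega_j^{k_j}}
 c_{k_j}\bigl(\vartheta_j^{k_j}(\mathbf g,\mathbf x)\bigr)\,d\mathbf x.
$$
Lift $\vartheta_j^{k_j}$ through $\lambda_{k_j}$ on the free generators.
This gives simple cocycles
$\widehat\vartheta_j:F\times\Omega_j^{k_j}\to\cA_{k_j}$. By
\eqref{eq:ck}, $\langle\widehat\vartheta_j\rangle=[\vartheta_j]$ for every
choice of lifts. The measure
$\kappa(\widehat\vartheta_j(\mathbf g,\mathbf x))$ is the empirical
distribution of the sample $\mathbf x$.

\emph{Step 1: $\rho^*u=[\theta_j]$.}
Continuity of $c$, followed by parts (i) and (ii) of
Lemma~\ref{lem:law}, gives
$$
 \rho^*u=\langle\rho_j\rangle=\langle\rho'_j\rangle
 =\langle\widehat\theta_j\rangle=[\theta_j].
$$

\emph{Step 2: $[\theta_j]=[\theta_j^s]$.}
Let $s_j:L/\Lambda\to\SL_n(\R)$ be a Borel map with finitely many values,
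uniformly close to $s$. The cocycle $\theta_j^{s_j}$ is cohomologous to
$\theta_j$. The usual prism homotopy has norm at most $d$, so
$[\theta_j]=[\theta_j^{s_j}]$.

Consider the finitely many free generators that occur in elements of $j$.
On them, $(\theta_j^s)^{k_j}$ takes finitely many values $\ell$. The
corresponding values $\ell'$ of $(\theta_j^{s_j})^{k_j}$ tend uniformly to
$\ell$ as $s_j$ tends to $s$. Apply Lemma~\ref{lem:paste}(ii) with
$\eps=\eps_j$ to each $\ell$. Use $a_{\ell,\ell}$ and $a_{\ell,\ell'}$ as
the lifts on these generators. Let $\eta_j$ and $\eta'_j$ be the simple
$\cG$-valued cocycles given there by $f_{\ell,\ell}$ and $f_{\ell,\ell'}$,
and by the identity on the other generators. Lemma~\ref{lem:law}(i) gives
$$
 [\theta_j^s]=\langle\eta_j\rangle,\qquad
 [\theta_j^{s_j}]=\langle\eta'_j\rangle.
$$
The cocycle $\eta_j$ does not depend on $s_j$, and it takes finitely many
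values on $j$. Since $c$ is continuous, we can choose $s_j$ so close to
$s$ that
$$
 \bigl|c(\eta_j(\mathbf g,y))-c(\eta'_j(\mathbf g,y))\bigr|<\eps_j
 \qquad\text{for all }\mathbf g\in j^{d+1}\text{ and almost all }y.
$$
Then $\langle\eta_j\rangle=\langle\eta'_j\rangle$, as required.

\emph{Step 3: $[\theta_j^s]=[\theta^s]$.}
By continuity in measure of $\alpha$, the $\Lambda$-valued functions
$\theta_j^s(g,\cdot)$ and $\theta^s(g,\cdot)$ agree on sets whose measure
tends to one. So their distributions for any $\mathbf g$ are at
$\ell^1$-distance tending to zero. By the choice of $k_j$, the same holds
in mean for the empirical distributions. Apply Lemma~\ref{lem:law}(ii)
over the product of the two sample spaces.

By definition, $[\theta^s]$ is the pullback under $\rho$ of the right side
of \eqref{eq:limit}. Since $\rho^*$ is injective by (A), the three steps
prove \eqref{eq:limit}.
\end{proof}

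\subsection{The number of points}

Let $K$ be a discrete group and let $v\in H_b^d(K^k)$. Write
$[k]=\{1,\ldots,k\}$, and let $e_i:K^k\to K^k$ replace coordinate $i$ by
the identity. Then
$$
 v=\sum_{S\subset[k]}v_S,\qquad
 v_S=\prod_{i\in S}(1-e_i^*)\prod_{i\notin S}e_i^*\,v.
$$
The class $v_S$ is pulled back from $K^S$, and $v_\varnothing=0$. These
coordinate projections also appear in \cite[Section~5.1]{B}. We claim that
\begin{equation}\label{eq:cross}
 v_S=0\qquad\text{if }2|S|>d.
\end{equation}
The Eilenberg--Zilber maps and homotopies are bounded in each degree. They
identify the normalized $\ell^1$-chain complex of $K^k$, up to homotopy,
with a completed tensor power. Under this identification,
$\prod_{i\in S}(1-e_i)$ projects the factors in $S$ to their parts of
positive degree. The boundary from degree two to degree one has the
bounded right inverse
$[g]\mapsto\sum_{p\ge0}2^{-p-1}[g^{2^p}|g^{2^p}]$. Each of these parts is
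therefore boundedly homotopy equivalent to a complex that starts in degree
two. This proves \eqref{eq:cross}.

For $\phi:[k]\to[m]$, let $\Delta_\phi:K^m\to K^k$ send $(g_i)$ to
$(g_{\phi(i)})$. Put
$$
 v^{(m)}=m^{-k}\sum_{\phi:[k]\to[m]}\Delta_\phi^*v\in H_b^d(K^m).
$$
The same formula on cochains does not increase the norm.

\begin{proof}[Proof of Theorem~\ref{thm:cont}\textup{(a)} and
\textup{(c)}]
\emph{Injectivity.}
Let $v\in H^d_{cb}(L^k)$ be symmetric. Restriction to the lattice
$\Lambda^k$ is injective \cite[Proposition~8.6.2]{Monod}, so we may regard
$v$ as a class on the discrete group $L^k$. Formula \eqref{eq:transfer}
defines $\Gamma_kv$ on all of $\cF$. Sorting the points $x_i$ by slabs
gives
$$
 (\Gamma_kv)|_{\cA_m}=\lambda_m^*v^{(m)}.
$$
If $\Gamma_kv$ vanishes on $\cG$, then it vanishes on $\cF$ by
Theorem~\ref{thm:main}. Hence $v^{(m)}=0$ for all $m$.

Suppose $v\ne0$, and let $m$ be the largest size of a set $S$ with
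$v_S\ne0$. The operator $\prod_{i=1}^m(1-e_i^*)$ annihilates
$\Delta_\phi^*v_S$ unless $\phi(S)=[m]$. Only the terms in which
$\phi:S\to[m]$ is bijective survive. By symmetry, each of them equals the
restriction of $v_{[m]}$ to $L^m$. This restriction is nonzero, so
$v^{(m)}\ne0$, a contradiction. This proves (a).

By (E), the inclusion $\cG\to\cF$ and the maps $\lambda_m$ induce
isomorphisms in $\ell^1$-homology. So the same argument works modulo null
classes: if $\Gamma_kv$ is null, then so is $v$.

\emph{Null classes are preserved.}
For a bounded cochain $c$ on $\Lambda^k$, put
$\Gamma_k^\Lambda c=\Gamma_k\bar c$. This is the $k$-point transfer for
the simple cocycle $\beta^s$ over $X\times L/\Lambda$. It is dual to a
bounded chain map, and so it preserves null classes. The prism homotopy
between $\beta$ and $\beta^s$ gives
$\Gamma_kv=\Gamma_k^\Lambda(v|_{\Lambda^k})$ for every
$v\in H_{cb}^d(L^k)$. Thus the map in (c) is well defined and injective.

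\emph{Surjectivity.}
Put $d'=\lfloor d/2\rfloor$, and let $v\in H_b^d(\Lambda^k)$ with $k$
arbitrary. Transfers are unchanged by permuting coordinates or adding
unused ones. Hence $\Gamma^\Lambda_m\Delta_\phi^*v_S$ depends only on the
partition of $S$ into fibers of $\phi$. A given partition with $p$ blocks
occurs for a proportion
$$
 m(m-1)\cdots(m-p+1)\,m^{-|S|}
$$
of all $\phi$. This is a polynomial in $1/m$ of degree less than $|S|$.
Its constant term is one if $p=|S|$, and zero otherwise. By
\eqref{eq:cross}, $\Gamma_m^\Lambda v^{(m)}$ is a polynomial in $1/m$ of
degree less than $d'$, with constant term $\Gamma_k^\Lambda v$. Lagrange
interpolation gives
$$
 \Gamma_k^\Lambda v=\sum_{m=1}^{d'}w_m\,\Gamma_m^\Lambda v^{(m)},
$$
with real numbers $w_m$ that depend only on $d$.

Apply this to the restrictions of the cocycles $c_{k_j}$ in
\eqref{eq:limit}. We obtain uniformly bounded cocycles $c'_j$ on
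$\Lambda^{d'}$ such that $\Gamma_{k_j}\bar c_{k_j}$ is cohomologous to
$\Gamma^\Lambda_{d'}c'_j$. Let $c'=\lim_jc'_j$ pointwise. Since $\beta^s$
is simple, $\Gamma^\Lambda_{d'}c'_j$ tends pointwise to
$\Gamma^\Lambda_{d'}c'$. Uniformly bounded pointwise limits commute with
evaluation on $\ell^1$-chains. For every $\ell^1$-cycle $z$ we therefore
have
$$
 \langle u,z\rangle
 =\lim_j\bigl\langle\Gamma_{k_j}\bar c_{k_j},z\bigr\rangle
 =\bigl\langle\Gamma_{d'}\overline{c'},z\bigr\rangle.
$$
Pull $\overline{c'}$ back to $L^k$, for any $k\ge d'$, and average over
$S_k$. This does not change its transfer, and (c) follows.
\end{proof}

\section{Final comments and remarks}\label{sec:5}

\begin{remark*}[Both factors contribute]
By Theorem~\ref{thm:cont}(a), $H_b^*(G)$ embeds in $H_b^*(\cG)$ for every
$G$. For even $n$, the bounded Euler class of $\SL_n(\R)$
\cite{BucherMonod} transfers to a nonzero class of degree $n$, even when
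$M$ is a ball.
\end{remark*}

\begin{remark*}[Surfaces and symplectic groups]
The assumption $n\ge3$ cannot be dropped from Theorem~\ref{thm:cont}. For
the two-disc, braids give infinitely many independent continuous classes
of degree two \cite{GG,Kimura}, whereas $H^2_{cb}(\SL_2(\R))$ is
one-dimensional. Our proof also does not cover the symplectic and
Hamiltonian groups of \cite{B}. Proposition~\ref{prop:handles} uses that
volume is the only metric obstruction to displacement, and this fails in
symplectic geometry.
\end{remark*}

Theorem~\ref{thm:main} applies to all bounded classes, but we have not
computed $H_b^*(\cF_n(G))$ in full. Theorem~\ref{thm:cont} says nothing
about classes without a $C^1$-continuous representative, and its part (c)
disregards null classes. This leaves the following question.

\begin{question*}
Is every class in $H_b^d\bigl(\Diff_0(M,\mu)\bigr)$, for $n\ge3$, the sum
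of a $C^1$-continuous class and a null class?
\end{question*}

\end{document}
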